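\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\B}{\mathbb B}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\F}{\mathcal F}
\newcommand{\M}{\mathcal M}
\newcommand{\Mb}{\overline{\mathcal M}}
\newcommand{\Le}{\mathcal L}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sinc}{sinc}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\title{The Hierarchy of Diffraction Limits in\\ Multidimensional Spectral Estimation}
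\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine how the optimal noise amplification in spectral estimation grows with the number $s$ of sources, in every dimension and at all but finitely many separations. Suppose the frequencies are $\Delta$-separated and the signal is sampled on a ball of radius $m$ in $\R^d$. There are constants $0=\gamma_0<1=\gamma_1<\gamma_2<\cdots$, independent of $d$, such that the minimax error is
\[
\exp\big(\Theta(s^{1/j})\big)\times\text{noise level}
\qquad\text{when}\qquad \gamma_{j-1}<m\Delta<\gamma_j,\quad 1\le j\le d.
\]
For $m\Delta>\gamma_d$ it is proportional to the noise level, uniformly in $s$. Thus there are exactly $d$ diffraction limits, and the first is Abbe's. The same law holds for every convex aperture and for the smallest singular value of nonharmonic Fourier matrices, each with its own thresholds.

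In the plane, MUSIC has amplification $\exp(O(\sqrt s))$ at every separation above Abbe's limit. In the same range, $\exp(O(\sqrt s))$ photons suffice to learn a superposition of $s$ Airy disks, which matches a lower bound of Chen and Moitra.

These results follow from a dimension reduction theorem. A multiplier of arbitrarily small bandwidth concentrates any $s$ weighted points near a $j$-dimensional plane, at cost $\exp(O(s^{1/(j+1)}))$. Its proof combines the polynomial method with H\"ormander's $L^2$ estimate.
\end{abstract}

\noindent{\bf 2020 MSC:} 42B10, 42C15, 32W05, 94A12

\medskip
\noindent{\bf Keywords:} Spectral estimation, super-resolution, diffraction limit, MUSIC, Ingham inequality, minimax rates

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Spectral estimation asks for the frequencies and amplitudes of an exponential sum
\begin{equation}\label{eq:model}
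y(x)=\sum_{k=1}^s a_ke^{2\pi i\theta_k\cdot x},\qquad \theta_k\in\R^d,\quad a_k\in\C,
\end{equation}
given noisy values $\tilde y=y+\eta$ on an aperture $mX$. Here $X\subset\R^d$ is a fixed shape and $m$ is its scale. If the frequencies are at mutual distance at least $\Delta$, the difficulty of the problem depends on $s$ and on the dimensionless separation
\[
\beta=m\Delta .
\]

Large $\beta$ is well understood. For the cube and the ball, Fannjiang and Li \cite{FL} proved that Gradient-MUSIC attains the minimax error, uniformly in $s$, once $\beta$ exceeds a large dimensional constant. Their closing discussion raises the questions of sharp thresholds and of how the aperture governs long-range interference between sources.

In one dimension the remaining range is also understood. For $X=(-1,1)$ the problem is stable when $\beta>1$, and noise can be amplified exponentially in $s$ when $\beta<1$ \cite{Moitra}. The value $\beta=1$ is Abbe's limit. Chen and Moitra \cite{CM} discovered that the plane behaves differently. Collinear sources cause no trouble above Abbe's limit, but patches of the hexagonal lattice force an amplification of $\exp(c\sqrt s)$ up to $\beta=\sqrt{4/3}$. The general upper bounds available in that range are exponential in $s$ or worse. It was therefore unclear whether a lattice patch is the worst configuration. A long curve, a tree or a fractal might be much harder to resolve than a solid patch with the same number of points.

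We show that this does not happen, and we describe all the regimes in every dimension.

\subsection{Informal sketch of the results}

Let $\gamma_j$ be the separation threshold for stable recovery, uniformly in $s$, of sources in $\R^j$ from samples on a ball. Our main result, Theorem~\ref{thm:phases}, says that in $\R^d$
\[
\frac{\text{Minimax Error}}{\text{Noise Level}}=
\begin{cases}
\exp\big(\Theta(s^{1/j})\big),&\gamma_{j-1}<\beta<\gamma_j,\quad 1\le j\le d,\\[2pt]
\Theta(1),&\beta>\gamma_d .
\end{cases}
\]
The thresholds increase strictly, so every phase occurs. In the plane the phases are $\exp(\Theta(s))$, $\exp(\Theta(\sqrt s))$ and $\Theta(1)$, with transitions at $\gamma_1=1$ and at $\gamma_2\in[1.154,1.531]$. The exponent takes only the values $1,1/2,\dots,1/d$.

The lower bounds come from $j$-dimensional patches and are easy. The substance is the upper bound, which has a stronger local form (Theorem~\ref{thm:structure}). Suppose that sources on $j$-dimensional planes can be resolved. Then an amplification larger than $Ce^R$ requires some ball of radius $R\Delta$ to contain $\gtrsim R^{j+1}$ sources. The total number of sources plays no role. This holds for every bounded open aperture, and its hypothesis involves only the $j$-dimensional projections of the aperture. For example, an annulus, however thin, passes through the first $d$ phases of the ball.

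The proof runs as follows. Any $s$ points in $\R^{j+1}$ lie on the zero set of a polynomial $P$ of degree $O(s^{1/(j+1)})$. We use $P$ only through the weight $\log|P|$, whose complex Hessian has mass near every source. Summing over the coordinate projections onto $\R^{j+1}$ and smoothing gives a weight that is strongly curved in $d-j$ complex directions near every source. By H\"ormander's estimate, the associated reproducing kernels concentrate near $j$-dimensional planes. Multiplying the sources by a suitable kernel reduces the problem to dimension $j$, and uses an arbitrarily small part of the aperture. This is why the thresholds are exact.

\subsection{Related work}

\paragraph{Well-separated sources.}
Stability for large $\beta$ goes back to Ingham \cite{Ingham} and Kahane \cite{Kahane}. Explicit sufficient separations for the ball are given in \cite{BKL,KL,CM}, and Hockmann \cite{Hockmann} bounds the Fisher information above the Rayleigh distance. These results, like \cite{FL}, concern the stable phase. On the line, a density condition can replace the gap condition \cite{Beurling}. In higher dimensions Landau's density condition \cite{Landau} is necessary but not sufficient. Theorem~\ref{thm:structure} gives a sufficient condition that combines low density with a lower-dimensional gap condition.

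\paragraph{Closely spaced sources.}
Starting with Donoho \cite{Donoho}, many papers study clusters of fixed size as $\beta\to0$ \cite{LiLiao,BGY,LiuZhang}. The worst clusters are collinear, and the bounds are exponential in the cluster size, as in the Tur\'an--Nazarov inequality \cite{Nazarov}. Li \cite{Li} obtains better bounds for configurations that are covered by few hyperplanes. The work closest to ours is \cite{CM}. It contains the lower bound $\exp(c\sqrt s)$, a polynomial algorithm for $\beta>1.531$, and an algorithm for all $\beta$ whose sample complexity has exponent $s^2$. We know of no earlier upper bound of the form $\exp(o(s))$ for all separated configurations in an unstable regime.

\paragraph{Methods.}
Passing to weak limits of translates is Beurling's method \cite{Beurling}. Feeding an auxiliary function found by linear algebra into H\"ormander's theorem \cite{Hormander} goes back to Bombieri \cite{Bombieri}. The idea that a failure to separate points is caused by a lower-dimensional subvariety underlies the theorem of Angehrn and Siu \cite{AS}. Estimates for $\bar\partial$ were applied to interpolation in \cite{BOC}, to the decay of Bergman kernels in \cite{Delin}, and to the construction of band-limited damping functions in \cite{Cohen}. The damping functions of \cite{Cohen} require a set that is porous on every line, whereas our sources may fill lines.

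\subsection{Organization of the paper}

Section~\ref{sec:setup} defines the error and the thresholds. Section~\ref{sec:structure} states the main theorems and reduces the upper bounds to dimension reduction. Sections~\ref{sec:cube} and~\ref{sec:ball} treat the cube and the ball. Section~\ref{sec:minimax} proves the lower bounds, and Section~\ref{sec:geometry} proves the dimension reduction theorem. Section~\ref{sec:conclusion} lists what remains open. The appendices contain two auxiliary proofs.

\subsection{Notation}

$B_r(\omega)$ is the closed ball of radius $r$ about $\omega$, in $\R^d$ or $\C^d$ according to context, and $B_r=B_r(0)$. The open unit ball of $\R^d$ is $\B$. A \emph{$j$-plane} is a real affine subspace of dimension $j$. A set is \emph{separated} if its points are at mutual distance at least $1$. We write $\sinc\zeta=\sin\zeta/\zeta$. Positive constants $c,C$ may change from line to line.

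For a distribution $T$ we write $\F T(x)=T(e^{2\pi ix\cdot(\cdot)})$, in the distributional sense when needed. The \emph{spectrum} of a function $G$ is the support of $\widehat G(x)=\int G(\omega)e^{-2\pi ix\cdot\omega}\,d\omega$. Thus $T(G)=\int\widehat G\,\F T$.

\section{General framework and set-up}\label{sec:setup}

We measure frequencies in units of $\Delta$. The signal \eqref{eq:model} is then $\F\mu$, where $\mu=\sum_ka_k\delta_{\theta_k}$ has separated support, and the aperture is $\beta X$.

\subsection{Error and noise amplification}

A \emph{test function} is a $C^1$ function $g$, supported in a ball of radius $1$, with $|g|\le1$ and $|\nabla g|\le1$. The error is measured in the local bounded-Lipschitz norm
\[
\|T\|=\sup\{|T(g)|: g\text{ is a test function}\}.
\]
This norm controls both amplitudes and locations. For instance, testing against a bump at $\theta_k$ shows that every estimate $\hat\mu$ satisfies
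\[
|a_k|\min\{1,\dist(\theta_k,\operatorname{supp}\hat\mu)\}\le C\|\mu-\hat\mu\|.
\]

For $r\in\{1,2\}$, let $\M_r$ be the class of measures $T$ with $\|T\|<\infty$ that are sums of $r$ measures with separated supports. Infinite supports are allowed. The case $r=1$ governs recovery of the amplitudes when the frequencies are known. The case $r=2$ governs the full problem, since it contains the difference of two candidate solutions.

\begin{definition}[Noise amplification]
Fix $p\in[1,\infty]$. For a bounded open set $Y$, let
\[
A_r(Y,s)=\sup_{T\ne0}\frac{\|T\|}{\|\F T\|_{L^p(Y)}},
\]
where $T$ ranges over sums of $r$ measures, each having at most $s$ atoms and separated support.
\end{definition}

For $p=2$, the worst smallest singular value of $a\mapsto\sum_ka_ke^{2\pi i\theta_k\cdot x}$ equals $1/A_1$ up to a factor $C\sqrt s$. Under noise with $\|\eta\|_{L^p(Y)}\le\varepsilon$, the minimax error over separated measures with at most $s$ atoms satisfies
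\begin{equation}\label{eq:minimax}
A_2(Y,s)\,\varepsilon\ \le\ \inf_{\hat\mu}\ \sup_{\mu,\eta}\|\hat\mu-\mu\|\ \le\ 2A_2(Y,s)\,\varepsilon .
\end{equation}
For the upper bound, output any admissible measure that fits the data within $\varepsilon$. For the lower bound, rescale $T=\mu-\mu'$ so that $\|\F T\|_{L^p(Y)}=2\varepsilon$, and give the estimator the midpoint of the two data sets.

It is convenient to use a weak norm on the data,
\[
[T]_Y=\sup\big\{|T(G)|:\ \widehat G\in C_c^\infty(Y),\ \|G\|_{L^1}\le1\big\}.
\]
It is invariant under translations of $T$. If $T$ has finite support, then
\begin{equation}\label{eq:weak}
[T]_Y\le\|\F T\|_{L^1(Y)}.
\end{equation}
Let $Y_\tau=\{x:B_\tau(x)\subset Y\}$. If $F$ is bounded and has spectrum in $B_\tau$, then
\begin{equation}\label{eq:multiply}
[FT]_{Y_\tau}\le\|F\|_\infty[T]_Y .
\end{equation}

\subsection{A normal form}

Fix $0<\rho\le1/4$ and $T\in\M_r$. Match two distinct atoms $p,p'$ of $T$ if $|p-p'|\le\rho$. Each atom has at most one partner. We may write
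\begin{equation}\label{eq:normal}
T(g)=\sum_p\Big(c_p\,g(p)+c_p'\,\frac{g(p')-g(p)}{|p'-p|}\Big).
\end{equation}
There is one term for each matched pair and one for each unmatched atom, and $c_p'=0$ in the latter case. With constants depending only on $d$,
\begin{equation}\label{eq:equiv}
c\rho\,\sup_p\max\{|c_p|,|c_p'|\}\le\|T\|\le C\sup_p\max\{|c_p|,|c_p'|\}.
\end{equation}
The upper bound holds because a unit ball meets boundedly many terms. For the lower bound, test an unmatched atom against a bump of radius $\rho$. Test a pair against a bump supported in $B_{1/2}(p)$ that is constant, or linear, on $B_{1/4}(p)$.

In a limit, matched atoms can merge into a dipole. We therefore put $\Mb_1=\M_1$, and we let $\Mb_2$ be defined like $\M_2$ with one extension. At each point $p$ common to the two separated sets we allow an additional term $g\mapsto c_p'\,\partial_ug(p)$, where $u$ is a real unit vector. Formulas \eqref{eq:normal} and \eqref{eq:equiv} remain valid with the difference quotient read as a derivative.

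\subsection{The thresholds}

\begin{definition}[Invisible distributions and diffraction limits]
A distribution $S\in\Mb_r$ is \emph{invisible on $Y$} if $S\ne0$ and $\F S$ vanishes on $Y$. For a bounded, open, convex set $X$ containing $0$, let $\gamma_j^{(r)}(X)$ be the supremum of those $\beta$ for which some $S\in\Mb_r$ supported on a $j$-plane is invisible on $\beta X$. We abbreviate $\alpha_j=\gamma_j^{(1)}$ and $\gamma_j=\gamma_j^{(2)}$.
\end{definition}

A finitely supported distribution has an entire Fourier transform and is never invisible. Accordingly we set $\alpha_0=\gamma_0=0$. The next proposition is proved in Appendix~\ref{app:thresholds}.

\begin{proposition}[Properties of the thresholds]\label{prop:thresholds}
Let $z_j$ be the first positive zero of the Bessel function $J_{j/2-1}$.
\begin{enumerate}
\item[(a)] Let $Y$ be open and let $V$ be a linear subspace. Some member of $\Mb_r$ supported on a translate of $V$ is invisible on $Y$ if and only if, within the Euclidean space $V$, some member of $\Mb_r$ is invisible on the orthogonal projection of $Y$.
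\item[(b)] All the thresholds are finite. If $X$ has minimal width $W$, then $\alpha_1(X)=1/W$ and $\gamma_1(X)=2/W$.
\item[(c)] For $X=\B$, the number $\gamma_j^{(r)}$ does not depend on $d\ge j$, and
\[
\big(\gamma_{j+1}^{(r)}\big)^2\ge\big(\gamma_j^{(r)}\big)^2+\tfrac14,\qquad
\gamma_j^{(r)}\le\frac{rz_j}{\pi},\qquad \gamma_2\ge\sqrt{4/3}.
\]
\end{enumerate}
\end{proposition}

We will use one standard window. Given $\tau>0$ and large $R$, put $\sigma=\tau/\sqrt d$, $N=\lfloor\sigma R/(8\sqrt d)\rfloor$ and
\[
w_R(z)=\prod_{a=1}^d\sinc(\sigma z_a/N)^N .
\]
Its spectrum lies in $B_\tau$, and $w_R\to1$ locally uniformly as $R\to\infty$. Since $|\sinc\zeta|\le e^{|\im\zeta|}\min\{1,1/|\zeta|\}$,
\begin{equation}\label{eq:window}
|w_R(z)|\le e^{\sigma|\im z|_1}\min\big\{1,(R/(8|z|))^N\big\},\qquad z\in\C^d .
\end{equation}

\section{Main structural theorem}\label{sec:structure}

\begin{theorem}[Instability requires a patch of higher dimension]\label{thm:structure}
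Let $Y\subset\R^d$ be bounded and open, let $r\in\{1,2\}$, and let $0\le j\le d$. Suppose that no member of $\Mb_r$ supported on a $j$-plane is invisible on $Y$. Then there are $\kappa,C>0$, depending only on $Y,r,j$, such that the following hold for all $T\in\M_r$.
\begin{enumerate}
\item[(a)] If $j=d$, then $\|T\|\le C[T]_Y$.
\item[(b)] If $j<d$, $R\ge1/\kappa$, and every ball of radius $R$ contains at most $(\kappa R)^{j+1}$ atoms of $T$, then
\[
\|T\|\le Ce^{R}\,[T]_Y .
\]
\end{enumerate}
\end{theorem}

\begin{theorem}[The hierarchy of diffraction limits]\label{thm:phases}
Let $X\subset\R^d$ be bounded, open and convex, with $0\in X$. Let $r\in\{1,2\}$, $1\le j\le d$ and $\beta>0$. With constants that do not depend on $s$, the following hold.
\begin{enumerate}
\item[(a)] If $\beta>\gamma^{(r)}_{j-1}(X)$, then $A_r(\beta X,s)\le\exp(Cs^{1/j})$ for all $s\ge1$.
\item[(b)] If $\beta<\gamma^{(r)}_{j}(X)$, then $A_r(\beta X,s)\ge\exp(cs^{1/j})$ for all large $s$.
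\item[(c)] If $\beta>\gamma^{(r)}_{d}(X)$, then $A_r(\beta X,s)\le C$ for all $s\ge1$.
\end{enumerate}
\end{theorem}

Together with \eqref{eq:minimax} and Proposition~\ref{prop:thresholds}, this is the law announced in the introduction. Parts (b) and (c) with $j=d$ identify $\gamma_j(\B)$ as the stability threshold in $\R^j$.

Part (c) follows from Theorem~\ref{thm:structure}(a) and \eqref{eq:weak}. Part (a) follows from Theorem~\ref{thm:structure}(b), applied with $j-1$ in place of $j$ and $R=\kappa^{-1}(2s)^{1/j}$. Part (b) is proved in Section~\ref{sec:minimax}.

\subsection{Dimension reduction}

A \emph{$\rho$-probe located at} $p\in\R^d$ is a linear functional
\[
\lambda(G)=c\,G(p)+c'\,\frac{G(p')-G(p)}{|p'-p|},\qquad |c|,|c'|\le1,\quad p'\in\R^d,\quad 0<|p'-p|\le\rho .
\]
Its \emph{leading coefficient} is $c$. Weighted point evaluations, where $c'=0$, are the main example.

\begin{theorem}[Dimension reduction]\label{thm:reduction}
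Let $0\le j<d$, $0<\tau\le1/20$, $0<\delta<1$ and $\rho=\tau/(4\sqrt d)$. There is $\kappa=\kappa(d,\tau,\delta)>0$ with the following property. Let $R\ge1/\kappa$, and let $\Lambda$ be a locally finite family of $\rho$-probes, at most $(\kappa R)^{j+1}$ of which are located in $B_R$. Suppose that one of them is located at $0$ and has leading coefficient of modulus at least $1/2$.

Then there are a $j$-plane $V$ and a function $F$, with spectrum in $B_\tau$ and $\|F\|_\infty\le e^R$, such that
\[
\max_{\lambda\in\Lambda}|\lambda(F)|=1,
\qquad\text{and}\qquad
|\lambda(F)|\le\delta\quad\text{if $\lambda$ is located at distance $>\tau$ from $V$.}
\]
\end{theorem}

No separation is assumed here, and the coefficients may have any dynamic range. The proof is in Section~\ref{sec:geometry}. To apply the theorem we need stability for measures that nearly lie on a plane.

\begin{lemma}[Nearly flat measures]\label{lem:flat}
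Under the hypothesis of Theorem~\ref{thm:structure} there is $\tau\in(0,1/20]$ with the following property. Let $S\in\M_r$ and let $V$ be a $j$-plane. If $|S(g)|\le\tau\|S\|$ for every test function $g$ supported at distance $>2\tau$ from $V$, then $[S]_{Y_\tau}\ge\tau\|S\|$.
\end{lemma}

\begin{proof}
Otherwise there are counterexamples $S_n,V_n$ with $\tau_n\to0$ and $\|S_n\|=1$. Write each $S_n$ in the form \eqref{eq:normal} with $\rho=1/4$. By \eqref{eq:equiv} the coefficients are uniformly bounded, and some term has a coefficient of modulus at least $c$. Translate so that this term has $p=0$.

Along a diagonal subsequence the points, the coefficients and the directions of $p'-p$ converge in every ball. Hence $S_n$ converges on Schwartz functions to some $S\in\Mb_r$. Distinct terms stay at distance at least $1/4$, so $S\neq0$.

Choose a smooth test function $g$ with $S(g)\ne0$. For large $n$ the plane $V_n$ comes within $2\tau_n$ of the support of $g$, so we may assume that $V_n$ converges to a $j$-plane $V$. Then $S$ annihilates all smooth test functions supported off $V$. Finally, $[S_n]_{Y_{\tau_n}}\to0$ gives $S(G)=0$ whenever $\widehat G\in C_c^\infty(Y)$. So $S$ is supported on $V$ and invisible on $Y$, a contradiction.
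\end{proof}

\subsection{Proof of Theorem~\ref{thm:structure}}

Part (a) is Lemma~\ref{lem:flat} with $V=\R^d$. For (b), take $\tau$ from that lemma and put $\rho=\tau/(4\sqrt d)$. Write $T\ne0$ in the form \eqref{eq:normal}, normalized so that $\sup_p\max\{|c_p|,|c_p'|\}=1$. For a smooth function $F$, the measure $FT$ has the same form, with $c_p$ and $c_p'$ replaced by
\[
\lambda_p(F)=c_pF(p)+c_p'\frac{F(p')-F(p)}{|p'-p|}
\qquad\text{and}\qquad
\lambda_p'(F)=c_p'F(p').
\]
These are probes located at $p$ and $p'$, one for each atom of $T$. After a translation, one of them is located at $0$ and has leading coefficient of modulus at least $1/2$.

Apply Theorem~\ref{thm:reduction} and put $S=FT$. By \eqref{eq:equiv}, $S\in\M_r$ and $\|S\|\ge c\rho$. A test function $g$ supported at distance $>2\tau$ from $V$ involves only probes located at distance $>\tau$ from $V$, so $|S(g)|\le C\delta$. We fix $\delta$, in terms of $d$ and $\tau$, so that $C\delta\le c\rho\tau$. Lemma~\ref{lem:flat} and \eqref{eq:multiply} then give
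\[
c\rho\tau\le[S]_{Y_\tau}\le e^R[T]_Y .
\]
Since $\|T\|\le C$, the theorem follows. \qed

\section{Model case 1: Discrete samples in a cube}\label{sec:cube}

Let $X=(-1,1)^d$, so that $\gamma_1(X)=1$. In this model the frequencies are $\Delta$-separated in the torus $\T^d$, where $\Delta\le1/2$. We observe $\tilde y$ at the integer points of $mX$, with $|\eta|\le\varepsilon$. The error is the norm $\|\cdot\|$ of the periodic extension of $\hat\mu-\mu$, in units of $\Delta$.

\begin{theorem}[Discrete samples in a cube]
Suppose that $\beta=m\Delta$ satisfies $\gamma_{j-1}(X)<\beta<\gamma_j(X)$ for some $1\le j\le d$. There are $c,C,s_0$, depending only on $d$ and $\beta$, such that for $s_0\le s\le(c/\Delta)^j$,
\[
\exp(cs^{1/j})\,\varepsilon\le\inf_{\hat\mu}\sup_{\mu,\eta}\|\hat\mu-\mu\|\le\exp(Cs^{1/j})\,\varepsilon .
\]
\end{theorem}

\begin{proof}
Let $\mu,\mu'$ be two candidates with signals $y,y'$, and let $T\in\M_2$ be the rescaled periodic extension of $\mu-\mu'$. Poisson summation gives
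\[
T(G)=\Delta^d\sum_{x\in\Z^d}\widehat G(\Delta x)\,(y-y')(x),
\qquad\text{so}\qquad
[T]_{\beta X}\le(2\beta+1)^d\max_{x\in mX\cap\Z^d}|(y-y')(x)| .
\]
Put $R=\kappa^{-1}(2s)^{1/j}$. If $c$ is small, then $R<1/(2\Delta)$, and each ball of radius $R$ contains at most $2s$ atoms of $T$. Theorem~\ref{thm:structure}(b) gives the upper bound, as in \eqref{eq:minimax}.

For the lower bound, use the measure from Proposition~\ref{prop:lower} below. It has diameter at most $Cs^{1/j}$, so it fits well inside a period, and its Fourier transform is small at every point of $\beta X$.
\end{proof}

Some restriction on $s$ is necessary on the torus. For example, if $\beta<1$ and $1/\Delta$ is an integer, then $1/\Delta$ equal sources spaced evenly around a coordinate circle give the same data as their translate by $\Delta/2$.

\section{Model case 2: Continuous samples in a ball}\label{sec:ball}

In this section $\alpha_j$ and $\gamma_j$ refer to the ball. In particular $\alpha_1=1/2$ and $\gamma_1=1$.

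\subsection{Obstructed apertures}

\begin{corollary}[Annuli]
Let $d\ge2$, $0<a<1$ and $X=\{a<|x|<1\}$. If $\gamma_{j-1}<\beta<\gamma_j$ with $1\le j\le d$, then $\log A_2(\beta X,s)\asymp s^{1/j}$ for large $s$. If $\beta>\gamma_{d-1}$, then $A_2(\beta X,s)\le\exp(Cs^{1/d})$.
\end{corollary}

\begin{proof}
The annulus and the ball have the same projections onto proper subspaces. The upper bounds therefore follow from Proposition~\ref{prop:thresholds}(a) and Theorem~\ref{thm:structure}(b). The lower bounds hold because $X\subset\B$.
\end{proof}

\subsection{MUSIC}

We recall the MUSIC function \cite{Schmidt} in the setting of \cite{FL}. The data are given on $2m\B$. Let $\nu$ be normalized Lebesgue measure on $m\B$, and define
\[
\phi_\omega(x)=e^{2\pi i\omega\cdot x},\qquad H(h)f(x)=\int h(x+x')f(x')\,d\nu(x').
\]
Let $U\subset L^2(\nu)$ be the span of the $\phi_{\theta_k}$, and let $\tilde U$ be the leading $s$-dimensional left singular space of $H(\tilde y)$. Put $q(\omega)=\dist(\phi_\omega,U)^2$ and $\tilde q(\omega)=\dist(\phi_\omega,\tilde U)^2$.

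\begin{corollary}[MUSIC below the stable phase]\label{cor:music}
Let $1\le j\le d$ and $m\Delta>\alpha_{j-1}$. There is $C$, depending only on $d$ and $m\Delta$, such that the following holds with $\Xi=\exp(Cs^{1/j})$. If $\min_k|a_k|\ge1$ and $|\eta|\le\varepsilon\le\Xi^{-3}/40$, then the set
\[
\{\omega:\tilde q(\omega)\le4\Xi^4\varepsilon^2\}
\]
contains every $\theta_k$, and each of its points is within $4\Xi^3\varepsilon\Delta$ of some $\theta_k$.
\end{corollary}

\begin{proof}
Take $\Delta=1$ and write $\vartheta=\{\theta_k\}$. By Theorem~\ref{thm:phases}(a) with $r=1$, the map $a\mapsto\sum_ka_k\phi_{\theta_k}$ has smallest singular value at least $1/\Xi$. The operator $H(y)$ is the product of this map, the diagonal matrix of amplitudes, and the transpose of the map. So it has range $U$, and $\sigma_s(H(y))\ge\Xi^{-2}$. Also $\|H(\eta)\|\le\varepsilon$, whence
\[
\|(I-P_{\tilde U})H(y)\|\le\sigma_{s+1}(H(\tilde y))+\varepsilon\le2\varepsilon .
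\]
As $\dim U=\dim\tilde U$, we get $\|P_U-P_{\tilde U}\|=\|(I-P_{\tilde U})P_U\|\le2\Xi^2\varepsilon$. Therefore $|\sqrt{\tilde q}-\sqrt q|\le2\Xi^2\varepsilon$, and it suffices to prove
\begin{equation}\label{eq:qlower}
\sqrt{q(\omega)}\ge\Xi^{-1}\min\{1,\dist(\omega,\vartheta)\}.
\end{equation}

Let $\omega\notin\vartheta$, and let $T=\delta_\omega-\sum_kb_k\delta_{\theta_k}$ with arbitrary $b_k$. Define
\[
F(\cdot)=\prod_{k:\,|\theta_k-\omega|<1}\sin\big(t\,u_k\cdot(\,\cdot-\theta_k)\big),
\qquad u_k=\frac{\omega-\theta_k}{|\omega-\theta_k|}.
\]
There are boundedly many factors. So for small $t$ the spectrum of $F$ lies in $B_\tau$, where $m-\tau>\alpha_{j-1}$. The measure $FT$ has separated support and at most $s+1$ atoms. At most one $\theta_k$ is at distance less than $1/2$ from $\omega$, so $|F(\omega)|\ge c\min\{1,\dist(\omega,\vartheta)\}$. Theorem~\ref{thm:structure}(b), with \eqref{eq:multiply} and \eqref{eq:weak}, gives $|F(\omega)|\le\exp(Cs^{1/j})\|\F T\|_{L^2(\nu)}$. Minimizing over the $b_k$ proves \eqref{eq:qlower}.
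\end{proof}

For $j=2$ the hypothesis reads $2m\Delta>1$, which is exactly Abbe's limit for the data aperture $2m\B$. So in every dimension $d\ge2$, MUSIC has amplification $\exp(O(\sqrt s))$ above Abbe's limit. Remark~\ref{rem:hex} shows that no method does better when $2m\Delta<\sqrt{4/3}$.

\subsection{Airy disks}

In the model of \cite{CM} one observes $n$ independent points of $\R^2$ with density $\mu*\mathcal A$. Here $\mu$ is a probability measure with $s$ atoms that are $\Delta$-separated, and $\mathcal A$ is the Airy density. Its Fourier transform is continuous, and positive on the open disc $m\B$, where $1/m$ is Abbe's distance.

\begin{corollary}[Photon complexity]
If $m\Delta>1$, some estimator satisfies $\E\|\hat\mu-\mu\|\le\exp(C\sqrt s)\,n^{-1/2}$, where $C$ depends only on $m\Delta$.
\end{corollary}

\begin{proof}
Take $\Delta=1$ and $1<m'<m$. Let $\tilde y$ be the Fourier transform of the empirical measure divided by $\F\mathcal A$. Then $\E\|\tilde y-\F\mu\|_{L^1(m'\B)}\le Cn^{-1/2}$. Choose an admissible $\hat\mu$ that minimizes $\|\tilde y-\F\hat\mu\|_{L^1(m'\B)}$ to within $n^{-1/2}$. Now apply Theorem~\ref{thm:phases}(a) with $p=1$ and $r=j=2$.
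\end{proof}

For $m\Delta<\sqrt{4/3}$, Chen and Moitra \cite{CM} show that $\exp(c\sqrt s)$ photons are necessary. Hence the photon complexity is $\exp(\Theta(\sqrt s))$ throughout $1<m\Delta<\sqrt{4/3}$.

\section{Minimax lower bounds}\label{sec:minimax}

The examples are truncations of invisible distributions.

\begin{proposition}\label{prop:lower}
Let $X$ be as in Theorem~\ref{thm:phases}, let $1\le j\le d$, and let $\beta<\gamma_j^{(r)}(X)$. For all large $R$ there is $T\in\M_r$, supported in $B_{2R}$ and with at most $CR^j$ atoms, such that
\[
\|T\|\ge c\qquad\text{and}\qquad\sup_{\beta X}|\F T|\le Ce^{-cR}.
\]
\end{proposition}

\begin{proof}
Choose $\beta'>\beta$ and $S\in\Mb_r$, supported on a $j$-plane, that is invisible on $\beta'X$. Choose $\tau$ with $\beta X\subset(\beta'X)_\tau$. By \eqref{eq:multiply}, $\F(w_RS)$ vanishes on $\beta X$. Since $w_R\to1$ locally, $\|w_RS\|\ge c$ for large $R$, and this is witnessed by a fixed smooth test function.

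Write $w_RS$ in normal form with $\rho=1/4$, and let $T_0$ be the sum of the terms with $|p|\le R$. There are at most $CR^j$ of them. By \eqref{eq:window} and Cauchy's estimate, the coefficients of the remaining terms are at most $C(R/(4|p|))^N$. Their sum is at most $Ce^{-cR}$. Hence $|\F T_0|\le Ce^{-cR}$ on $\beta X$.

It remains to remove dipoles. Replace each $\partial_ug(p)$ by $(g(p+hu)-g(p))/h$. Assign the atom at $p$ to the first separated set and the atom at $p+hu$ to the second. Then dilate by $(1-2h)^{-1}$ to restore the separation. As $h\to0$ the resulting measures converge to $T_0$, and their Fourier transforms converge uniformly on $\beta X$. Take $h$ small.
\end{proof}

Choosing $R=cs^{1/j}$ proves Theorem~\ref{thm:phases}(b).

\begin{remark}[Amplitudes bounded below]\label{rem:hex}
The measures above may have very small amplitudes. For the ball with $d\ge2$ and $\beta<\sqrt{4/3}$, a variant of the example in \cite{CM} avoids this. Let $\Gamma$ be a planar hexagonal lattice with spacing slightly larger than $1$. The distribution $g\mapsto\sum_{\theta\in\Gamma}\partial_1g(\theta)$ is invisible on a ball larger than $\beta\B$. Put
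\[
\mu_h=\sum_{\theta\in\Gamma\cap B_R}\big(2+2h\,\partial_1w_R(\theta)\big)\,\delta_{\theta+hw_R(\theta)e_1}.
\]
For small $h$ this measure is separated, has $s\asymp R^2$ atoms, and has amplitudes in $[1,3]$. Taylor expansion and the tail estimate above give $|\F(\mu_h-\mu_0)|\le Che^{-cR}+Ch^2R^2$ on $\beta\B$. The source at the origin has moved by $h$. So for $\varepsilon\le\exp(-C\sqrt s)$ and large $s$, every method has location error at least $\exp(c\sqrt s)\,\varepsilon$ on this class.
\end{remark}

\section{Geometric analysis: Proof of the dimension reduction theorem}\label{sec:geometry}

Fix $j,\tau,\delta,\rho$ as in Theorem~\ref{thm:reduction}, and let $\sigma=\tau/\sqrt d$. We first construct a plurisubharmonic (psh) weight that is curved near every probe. We then show that curvature concentrates reproducing kernels. The multiplier will be an extremal kernel.

For a smooth real function $\psi$ on $\C^d$, write
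\[
\Le_\psi(z;v)=\sum_{a,b}\frac{\partial^2\psi}{\partial z_a\partial\bar z_b}(z)\,v_a\bar v_b
\]
for its Levi form. For a psh function that is not smooth, $\Le_\psi(\cdot\,;v)$ is a positive measure. The trace of the Levi form is a quarter of the Laplacian $\nabla^2\psi$.

\subsection{A weight with curvature near every probe}

The following lemma is where the number of points enters. It is proved in Appendix~\ref{app:weight}.

\begin{lemma}\label{lem:poly}
Let $1\le D\le R$, and let $E\subset\Z^k\cap B_{2R}$ have at most $D^k$ points. There is a continuous psh function $\varphi$ on $\C^k$ such that
\[
-CD\log(2R/D)\le\varphi(z)\le CD\log(2+|z|/R)
\qquad\text{and}\qquad
\int_{B_2(x)}\nabla^2\varphi\ge c\quad(x\in E).
\]
The constants depend only on $k$.
\end{lemma}

\begin{lemma}[Curvature in $d-j$ directions]\label{lem:weight}
Let $L\ge1$, $R\ge\sqrt d$ and $1\le D\le R$. Let $E\subset\R^d\cap B_R$ have at most $D^{j+1}$ points. There is a smooth psh function $\Phi$ on $\C^d$ such that
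\begin{equation}\label{eq:Phi}
-CD\log(2R/D)\le\Phi(z)\le CD\log(2+|z|/R),
\end{equation}
with $C=C(d,L)$, and with the following property. For each $p\in E$ there is a complex subspace $W_p$ of dimension $j$ such that
\begin{equation}\label{eq:curv}
\Le_\Phi(z;v)\ge L^2\dist(v,W_p)^2\qquad\text{for all }z\in B_{2L}(p),\ v\in\C^d.
\end{equation}
\end{lemma}

\begin{proof}
Put $k=j+1$. For each set $I$ of $k$ coordinates, project $E$ to $\R^I$ and round to $\Z^I$. Let $\varphi_I$ be the function on $\C^I$ given by Lemma~\ref{lem:poly}. Let $\chi$ be a smooth, compactly supported probability density on $\C^k$ with $\chi\ge c_L>0$ on the ball of radius $2L+\sqrt d+2$. Define
\[
\Phi(z)=t\sum_I(\varphi_I*\chi)(z_I),
\]
with $t=t(d,L)$ to be chosen. The bounds \eqref{eq:Phi} follow from those for $\varphi_I$.

Fix $p\in E$, and let $x_I$ be the rounded projection of $p$. The Hermitian form
\[
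Q_I(u)=\int_{B_2(x_I)}\Le_{\varphi_I}(\cdot\,;u),\qquad u\in\C^I,
\]
is positive semidefinite and has trace at least $c$. For $z\in B_{2L}(p)$, positivity of the Levi measures gives
\[
\Le_\Phi(z;v)\ge tc_LQ(v),\qquad Q(v)=\sum_IQ_I(v_I).
\]
The form $Q$ does not depend on $z$.

Let $W\subset\C^d$ be any subspace of dimension $k$, and let $O$ be a $d\times k$ matrix whose columns are an orthonormal basis of $W$. By the Cauchy--Binet formula, some $k\times k$ submatrix $O_I$ has $|\det O_I|^2\ge2^{-d}$. Its singular values are at most $1$, so each is at least $2^{-d/2}$. Let $u$ be a unit vector with $Q_I(u)\ge c/k$. There is $v\in W$ with $v_I=u$ and $|v|^2\le2^d$, and so $Q(v)\ge c'|v|^2$ with $c'=c'(d)>0$.

By the min-max principle, the $(j+1)$-th smallest eigenvalue of $Q$ is at least $c'$. Let $W_p$ be spanned by eigenvectors for the $j$ smallest eigenvalues. Then $Q(v)\ge c'\dist(v,W_p)^2$, and we take $t=L^2/(c_Lc')$.
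\end{proof}

The subspaces $W_p$ are complex, but the probes are real. The next observation converts one to the other.

\begin{lemma}\label{lem:real}
For every complex subspace $W\subset\C^d$ of dimension $j<d$, there is a real subspace $V_0\subset\R^d$ of dimension $j$ such that $\dist(x,V_0)\le\sqrt d\,\dist(x,W)$ for all $x\in\R^d$.
\end{lemma}

\begin{proof}
Let $\Pi$ be the orthogonal projection onto $W$. For real $x$ we have $\dist(x,W)^2=x\cdot(I-\re\Pi)x$. The real symmetric matrix $\re\Pi$ has trace $j$ and eigenvalues in $[0,1]$. Its $(j+1)$-th largest eigenvalue is therefore at most $j/(j+1)\le1-1/d$. Let $V_0$ be spanned by eigenvectors for the $j$ largest eigenvalues.
\end{proof}

\subsection{Concentration of reproducing kernels}

We add a background weight of small exponential type. Put $b=100/\sigma$. Let $g_0$ be the even function with $g_0(0)=0$ and $g_0''(t)=400/(b^2+t^2)$, and set $\psi_0(z)=\sum_ag_0(\im z_a)$. Then $g_0'$ increases to $2\pi\sigma$ at infinity, so
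\begin{equation}\label{eq:psi0}
3\sigma|\im z|_1-C\le\psi_0(z)\le2\pi\sigma|\im z|_1,
\qquad
\Le_{\psi_0}(z;v)=\sum_a\frac{100\,|v_a|^2}{b^2+(\im z_a)^2}.
\end{equation}

Let $\Omega\subset\C^d$ be an open ball, let $\Phi$ be smooth and psh on $\C^d$, and put $\psi=\psi_0+\Phi$. Let $\mathcal H$ be the Hilbert space of holomorphic functions in $L^2(\Omega,e^{-\psi})$. We use H\"ormander's estimate \cite{Hormander} in the following form \cite[Chapter VIII, Theorem 6.1]{Demailly}. If $u\in L^2(\Omega,e^{-\psi})$ is orthogonal to $\mathcal H$, then
\begin{equation}\label{eq:hormander}
\int_\Omega|u|^2e^{-\psi}\le\int_\Omega\sup_{v\ne0}\frac{\big|\sum_a(\partial u/\partial\bar z_a)\,\bar v_a\big|^2}{\Le_\psi(z;v)}\,e^{-\psi}.
\end{equation}

\begin{lemma}[Concentration]\label{lem:concentration}
Let $p,p'\in\Omega\cap\R^d$ with $|p-p'|\le\rho$. Let $K\in\mathcal H$ have norm $1$, and suppose that $\langle F,K\rangle$ is a fixed linear combination of $F(p)$ and $F(p')$ for all $F\in\mathcal H$. Let $\P$ be the probability measure $|K|^2e^{-\psi}$ on $\Omega$.
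\begin{enumerate}
\item[(a)] $\E|z-p|^6\le C_0$.
\item[(b)] Let $L\ge1$, and let $\ell$ be a complex linear form of norm $1$. If $\Le_\Phi(z;v)\ge L^2|\ell(v)|^2$ for $z\in B_L(p)$, then $\P\big(|\ell(z-p)|\ge2\rho\big)\le C_0L^{-2}$.
\end{enumerate}
The constant $C_0$ depends only on $d$ and $\tau$. In particular it does not depend on $\Phi$ or $\Omega$.
\end{lemma}

\begin{proof}
Let $h$ be a holomorphic polynomial that vanishes at $p$ and $p'$. Then $\langle F,\bar hK\rangle=\langle hF,K\rangle=0$ for all $F\in\mathcal H$. Applying \eqref{eq:hormander} to $u=\bar hK$ gives
\begin{equation}\label{eq:variance}
\E|h|^2\le\E\sup_{v\ne0}\frac{|\partial h(z)v|^2}{\Le_\psi(z;v)} .
\end{equation}

(a) Fix a coordinate $a$, put $\zeta=z_a-p_a$, and take $h=\zeta^2(\zeta-(p_a'-p_a))$. Since $p$ is real, $|\im z_a|\le|\zeta|$. By \eqref{eq:psi0}, the supremum in \eqref{eq:variance} is at most
\[
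(3|\zeta|^2+2|\zeta|)^2\,\frac{b^2+|\zeta|^2}{100}\le0.09\,|\zeta|^6+C(1+|\zeta|^5).
\]
On the other hand, $|h|^2\ge|\zeta|^6-C(1+|\zeta|^5)$. All moments are finite because $\Omega$ is bounded. Therefore $0.91\,\E|\zeta|^6\le C(1+\E|\zeta|^5)$, and H\"older's inequality bounds $\E|\zeta|^6$.

(b) Take $h=\ell(z-p)\,\ell(z-p')$. Then $|\partial h(z)v|\le(2|z-p|+1)|\ell(v)|$. The ratio $|\ell(v)|^2/\Le_\psi(z;v)$ is at most $L^{-2}$ on $B_L(p)$. By \eqref{eq:psi0} it is at most $b^2+|z-p|^2$ everywhere. So \eqref{eq:variance} and part (a) give
\[
\E|h|^2\le CL^{-2}\,\E(1+|z-p|^2)+C\,\E\big[|z-p|^4;\ |z-p|>L\big]\le CL^{-2}.
\]
If $|\ell(z-p)|\ge2\rho$, then $|h|\ge2\rho^2$. Markov's inequality finishes the proof.
\end{proof}

\subsection{Completion of the proof of Theorem~\ref{thm:reduction}}

Fix $L\ge1$ with $64C_0L^{-2}\le\delta^2/4$. From now on, constants may depend on $d,\tau,\delta$, but not on $\kappa$, $R$ or $\Lambda$. We will take $\kappa$ small, which also makes $R\ge1/\kappa$ large. Put
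\[
D=\kappa R,\qquad\Theta=D\log(2/\kappa).
\]
Then $D$ and $\Theta$ are arbitrarily small multiples of $R$, whereas the exponent $N$ in \eqref{eq:window} is comparable to $R$.

Let $\Phi$ be given by Lemma~\ref{lem:weight} for the set of locations of probes in $B_R$. For large $n$, let $\mathcal H_n$ be the space above with $\psi=\psi_0+\Phi$ and $\Omega=\{|z|<n\}$. For each probe $\lambda$ located in $B_{n-2}$, let $M_\lambda$ be the norm on $\mathcal H_n$ of the functional $F\mapsto\lambda(w_RF)$. When $M_\lambda>0$, write
\[
\lambda(w_RF)=M_\lambda\langle F,K_\lambda\rangle,\qquad\|K_\lambda\|=1 .
\]
Lemma~\ref{lem:concentration} applies to each $K_\lambda$.

\paragraph{Step 1: The largest functional is located in $B_R$.}
Let $F\in\mathcal H_n$ have norm at most $1$. The sub-mean value inequality on unit balls, with \eqref{eq:Phi} and \eqref{eq:psi0}, gives
\[
|F(z)|\le Ce^{\pi\sigma|\im z|_1}(2+|z|/R)^{CD}\qquad(|z|\le n-1).
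\]
Take $\kappa$ so small that $CD\le N/2$. For $|z|\ge R/2$ we have $2+|z|/R\le8|z|/R$. So \eqref{eq:window} yields
\begin{equation}\label{eq:growth}
|w_R(z)F(z)|\le Ce^{5\sigma|\im z|_1}\times
\begin{cases}3^{CD},&|z|\le R/2,\\ 2^{-N},&R/2\le|z|\le n-1 .\end{cases}
\end{equation}
By Cauchy's estimate, a probe located at $p$ satisfies $|\lambda(G)|\le C\sup_{B_1(p)}|G|$, with the supremum over the complex ball. Hence $M_\lambda\le C2^{-N}$ for probes located outside $B_R$.

Now let $G_0(z)=\prod_a\sinc(\sigma z_a)$. The lower bounds in \eqref{eq:Phi} and \eqref{eq:psi0} give $\|G_0\|_{\mathcal H_n}\le Ce^{C\Theta}$. The function $w_RG_0$ equals $1$ at the origin and is bounded by $1$ on $\R^d$. By Bernstein's inequality its gradient on $\R^d$ is at most $2\tau$. The distinguished probe at the origin therefore takes a value of modulus at least $1/2-2\tau\ge1/4$ on it. Consequently
\begin{equation}\label{eq:Mlower}
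M:=\max_\lambda M_\lambda\ge ce^{-C\Theta}.
\end{equation}
For small $\kappa$ this exceeds $C2^{-N}$. So the maximum is attained by a probe $\lambda_*$ located at some $p_*\in B_R$. Put $K_*=K_{\lambda_*}$ and $F_n=w_RK_*/M$. Then
\begin{equation}\label{eq:peak}
\lambda_*(F_n)=1,\qquad|\lambda(F_n)|\le|\langle K_*,K_\lambda\rangle|\le1 .
\end{equation}
(If $M_\lambda=0$, then $\lambda(F_n)=0$.)

\paragraph{Step 2: Probes away from a plane are small.}
Let $V=p_*+V_0$, where $V_0$ is obtained from $W_{p_*}$ by Lemma~\ref{lem:real}. Let $\lambda$ be located at $p$ with $\dist(p,V)>\tau$. We claim that there are disjoint sets $Z_*$ and $Z$ that carry all but $\delta^2/4$ of the mass of $|K_*|^2e^{-\psi}$ and of $|K_\lambda|^2e^{-\psi}$, respectively.

If $|p-p_*|>L$, take $Z_*=B_{L/2}(p_*)$ and $Z=B_{L/2}(p)$. By Lemma~\ref{lem:concentration}(a), the mass outside each is at most $64C_0L^{-6}$.

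If $|p-p_*|\le L$, note that $\dist(p-p_*,W_{p_*})>\tau/\sqrt d=4\rho$. So there is a linear form $\ell$ of norm $1$ that vanishes on $W_{p_*}$ and has $|\ell(p-p_*)|>4\rho$. By \eqref{eq:curv}, $\Le_\Phi(z;v)\ge L^2|\ell(v)|^2$ on $B_{2L}(p_*)$. This ball contains both $B_L(p_*)$ and $B_L(p)$. Lemma~\ref{lem:concentration}(b) proves the claim with
\[
Z_*=\{|\ell(z-p_*)|<2\rho\},\qquad Z=\{|\ell(z-p)|<2\rho\}.
\]

Split the integral $\langle K_*,K_\lambda\rangle$ over $Z_*$ and its complement. On the first part $K_\lambda$ has norm at most $\delta/2$, and on the second part $K_*$ does. By Cauchy--Schwarz and \eqref{eq:peak}, $|\lambda(F_n)|\le\delta$.

\paragraph{Step 3: Passage to an entire function.}
There are finitely many choices of $\lambda_*$, and $V$ depends only on $\lambda_*$. So both are constant along a subsequence of $n$. By \eqref{eq:growth}, \eqref{eq:Mlower} and Montel's theorem, a further subsequence of $F_n$ converges locally uniformly to an entire function $F$ with
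\[
|F(z)|\le C3^{CD}e^{C\Theta}e^{5\sigma|\im z|_1}\le e^Re^{5\sigma|\im z|_1}.
\]
The last inequality holds for small $\kappa$. By the Paley--Wiener--Schwartz theorem, the spectrum of $F$ lies in $[-\sigma,\sigma]^d\subset B_\tau$. The relations \eqref{eq:peak} and the bound of Step 2 pass to the limit for each probe. \qed

\section{Conclusion and discussion}\label{sec:conclusion}

For a convex aperture, the worst-case cost of resolving $s$ separated sources is decided by one integer: the least dimension of a plane that carries an invisible configuration. A patch of that configuration is extremal, up to the constant in the exponent. Abbe's limit, although it is not the threshold for stability when $d\ge2$, is exactly the point at which this integer ceases to be $1$.

Several questions remain. We have not computed $\gamma_j$ for $j\ge2$, and the value of $\gamma_2$ is the main open problem of \cite{CM}. Theorem~\ref{thm:phases} does not determine the growth at the critical values themselves. Its constants come partly from a compactness argument, and we have not tracked them as $\beta$ approaches a threshold. The estimator behind \eqref{eq:minimax} is not computationally efficient. Corollary~\ref{cor:music} shows that MUSIC reaches the phase $\exp(O(\sqrt s))$ exactly at the first threshold, but we do not know whether it reaches the later phases at the optimal separations. Finally, the method needs an aperture with interior, and does not apply to samples on a sphere.

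\appendix

\section{Proof of Lemma~\ref{lem:poly}}\label{app:weight}

We use two classical facts about a nonzero real polynomial $P$ of degree at most $n$ in $k$ variables.
\begin{itemize}
\item If $P(x)=0$, then $\int_{B_1(x)}\nabla^2\log|P|\ge c_k>0$, where the ball is complex. This is Lelong's lower bound for the area of an analytic set \cite[Chapter III]{Demailly}.
\item If $Q\subset\R^k$ is a cube and $Z\subset Q$ has positive measure, then $\sup_Q|P|\le(4k|Q|/|Z|)^n\sup_Z|P|$. This is the Remez inequality of \cite{BG}.
\end{itemize}
The logarithm of a polynomial vanishing on $E$ has the required curvature, but may be too negative. We truncate it, and then repeat the construction for the points that the truncation affects.

Let $n=\lceil kD\rceil$. Since $\binom{n+k}{k}>D^k$, there is a nonzero real polynomial $P$ of degree at most $n$ that vanishes on $E$. Normalize it so that $\sup_Q|P|=1$ on $Q=[-3R,3R]^k$. Bernstein's growth bound, applied in each variable, gives
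\[
u(z):=\log|P(z)|\le CD\log(2+|z|/R),\qquad z\in\C^k .
\]
Let $\chi$ be a fixed smooth probability density supported in the unit ball of $\C^k$. Put
\[
u_1=u*\chi,\qquad\varphi_0=\max\{u_1,-H\},\qquad H=C_1D\log(2R/D),
\]
with $C_1$ to be chosen. The function $\varphi_0$ is continuous and psh, and it satisfies both pointwise bounds of the lemma.

Call $x\in E$ \emph{good} if $u_1>-H$ on the complex ball $B_2(x)$. For such $x$, Lelong's bound gives
\[
\int_{B_2(x)}\nabla^2\varphi_0=\int_{B_2(x)}\nabla^2u_1\ge\int_{B_1(x)}\nabla^2u\ge c_k .
\]

Suppose that $x$ is not good, so that $u_1(z)\le-H$ for some $z\in B_2(x)$. Let $\omega$ lie in the real unit cube centered at $x$. The ball $B'=B_{3+\sqrt k}(\omega)$ contains $B_1(z)$, and $u-C_2D\le0$ on $B'$ for some $C_2=C_2(k)$. By subharmonicity, and because $\chi$ is bounded,
\[
u(\omega)-C_2D\le\frac1{|B'|}\int_{B'}(u-C_2D)\le c\,\big(u_1(z)-C_2D\big)\le-cH .
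\]
These unit cubes lie in $Q$ and have disjoint interiors. By the Remez inequality, the number of points that are not good is at most
\[
4k(6R)^k\exp\big((C_2D-cH)/n\big).
\]
Since $kD\le n\le2kD$, this is at most $(D/2)^k$ when $C_1=C_1(k)$ is large enough.

Repeat the construction for the points that are not good, with $D/2$ in place of $D$, and continue. This gives functions $\varphi_i$ with parameters $2^{-i}D$. No points remain once $2^{-i}D<1$. Let $\varphi=\sum_i\varphi_i$. Every point of $E$ is good at some stage, and all the summands are psh, so the curvature bound holds. The pointwise bounds follow from
\[
\sum_{i\ge0}2^{-i}D\le2D,\qquad\sum_{i\ge0}2^{-i}D\log(2^{i+1}R/D)\le CD\log(2R/D). \qquad\qed
\]

\section{Proof of Proposition~\ref{prop:thresholds}}\label{app:thresholds}

\paragraph{Part (a).}
Let $S$ be invisible on $Y$. After a translation it is supported on $V$. Suppose that $\ell S\ne0$ for some real linear form $\ell$ vanishing on $V$. Then $\ell S$ belongs to $\M_1$, is supported on $V$, and is invisible on $Y$, so we replace $S$ by $\ell S$. If there is no such $\ell$, all dipoles of $S$ are tangent to $V$. In both cases $S$ is now a distribution on $V$. Its Fourier transform is constant along $V^\perp$, so it vanishes on $Y$ exactly when it vanishes on $Y+V^\perp$. This also proves the converse.

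\paragraph{Part (c).}
By (a), the thresholds of the ball may be computed in $\R^j$. If $S$ is invisible on $\beta\B\subset\R^j$, then $S\otimes\sum_{n\in\Z}(-1)^n\delta_n$ belongs to $\Mb_r$ in $\R^{j+1}$. Its Fourier transform is supported where the first $j$ coordinates have norm at least $\beta$ and the last lies in $\Z+\frac12$. This proves the first inequality for $j\ge1$. For $j=0$ it follows from the examples in (b).

The sum of the dipoles $\partial_1\delta_\theta$ over the hexagonal lattice of spacing $1$ has Fourier transform supported on the nonzero points of the dual lattice. These have norm at least $\sqrt{4/3}$, so $\gamma_2\ge\sqrt{4/3}$.

For the upper bound we use Ingham's theorem in the form of \cite{BKL}; see also \cite[Chapter 8]{KL}. If $\beta'>z_j/\pi$, the exponentials with frequencies in any separated subset of $\R^j$ form a Riesz sequence in $L^2(\beta'\B)$. Suppose that $S\in\Mb_r$ is invisible on $\beta\B$, where $\beta>r\beta'$, and let $\omega$ be a point of its support. For each of the $r$ separated sets $\vartheta$ that define $S$, the set
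\[
\{\omega\}\cup\{\theta\in\vartheta:|\theta-\omega|\ge1\}
\]
is separated. The biorthogonal system provides a bounded function, with spectrum in $B_{\beta'}$, that equals $1$ at $\omega$ and vanishes on the rest of this set. Multiply $S$ by these $r$ functions. Distant atoms are annihilated, and so are distant dipoles, since the product has double zeros there. The result is nonzero, finitely supported, and invisible on $(\beta-r\beta')\B$, which is impossible. Hence $\gamma_j^{(r)}\le rz_j/\pi$.

\paragraph{Part (b).}
Finiteness follows from the last bound, because $X$ contains a ball. On the line, $z_1=\pi/2$ gives $\gamma_1^{(r)}\le r/2$ for the interval $(-1,1)$. Equality is attained by $\sum_n(-1)^n\delta_n$ for $r=1$ and by $\sum_n(\delta_n-\delta_{n+1/2})$ for $r=2$. Multiplication by a character preserves $\Mb_r$ and translates the Fourier transform. So an open interval admits an invisible member of $\Mb_r$ if its length is at most $r$, and admits none if it is longer. The shortest projection of $\beta X$ onto a line has length $\beta W$, and (a) gives $\gamma_1^{(r)}(X)=r/W$. \qed

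\end{document}
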